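\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\D}{{\mathrm D}}
\newcommand{\ms}{(X,\d,\mm)}
\newcommand{\CD}{{\rm CD}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Tangent cones and angles in $\CD(K,N)$ spaces]{Tangent cones and angles in $\CD(K,N)$ spaces with generic tangent norms}
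\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the first order geometry of $\CD(K,N)$ spaces, with no Riemannian, non-branching or non-collapsing assumption. Such a space carries a norm at almost every point, by Cheeger's differentiation theorem. We exhibit an open and dense set of norms with the following property: the part of the space where the norm belongs to this set is rectifiable, and its tangent cones are almost everywhere unique and normed. The set contains the Euclidean norms, the $\ell^p$ norms for $1<p<\infty$, and a $C^\infty$-dense family of Finsler norms. As a consequence we obtain a cosine formula in two independent variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two geodesics $\gamma,\eta$ issuing from a point $x$ of a Riemannian manifold separate at a rate prescribed by their angle. On a Finsler manifold angles are no longer symmetric, but the rate is still prescribed by the initial velocities:
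\begin{equation}\label{eq:law}
\d(\gamma_s,\eta_t)=\|s\dot\gamma_0-t\dot\eta_0\|_x+o(s+t).
\end{equation}
This law of cosines expresses the fact that small balls look like balls of a normed space. We ask whether this fact survives when smoothness is replaced by the curvature-dimension condition $\CD(K,N)$ of Lott, Sturm and Villani \cite{LV,S}.

In the Riemannian case the answer is known. Honda \cite{Ho} proved the cosine formula with $s=t$ almost everywhere on Ricci limit spaces. Han and Mondino \cite{HM} extended it to $\RCD^*(K,N)$ spaces, and identified the resulting angle with the one defined in \cite{M} by differentiating distance functions. Their proof rests on the Euclidean tangent cones provided by \cite{GMR,MN}, and hence on the splitting theorem \cite{G-S}, which fails already in normed spaces.

Whether every $\CD(K,N)$ space is rectifiable, with normed tangent cones, is a long-standing open problem. Magnabosco, Mondino and Rossi \cite{MMR} proved it when the tangent cones are assumed to be unique and the measure has positive and finite $n$-dimensional densities, with $n<5$ or $n=N$. Li \cite{Li} removed the uniqueness assumption for $n=N$. Non-commutative sub-Finsler Carnot groups do not satisfy the curvature-dimension condition \cite{SF}, and by \cite{MMR} this lifts the restriction $n<5$ when the tangents are unique. There are also results under Busemann-type conditions \cite{HY,FT}.

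There is a natural candidate for the tangent cone. By Cheeger's theorem \cite{C}, almost every point $x$ of a $\CD(K,N)$ space has a finite-dimensional normed space $(T_xX,\|\cdot\|_x)$, dual to the differentials of Lipschitz functions. We call $\|\cdot\|_x$ the \emph{tangent norm}. The $\RCD$ spaces are those in which it is Euclidean almost everywhere. In a general space with a Poincar\'e inequality, $T_xX$ is only a quotient of the tangent cones: in the Heisenberg group it is a plane.

Our main result solves the problem for generic tangent norms. Let $\mathcal B_k$ be the Banach--Mazur compactum of $k$-dimensional normed spaces. By a \emph{Finsler norm} we mean a norm whose square is smooth, with positive definite Hessian, away from the origin.

\begin{theorem}[Rectifiability for generic tangent norms]\label{thm:main}
For every $N\in(1,\infty)$ and $k\ge1$ there is an open and dense set $\mathcal O_{k,N}\subset\mathcal B_k$ with the following property. Let $\ms$ be a $\CD(K,N)$ space and let
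\[
\mathcal R_k:=\{x\in X:\ (T_xX,\|\cdot\|_x)\in\mathcal O_{k,N}\}.
\]
\begin{enumerate}
\item[i)] Up to a negligible set, $\mathcal R_k$ is a countable union of Borel sets bi-Lipschitz to subsets of $\R^k$, and $\mm\llcorner\mathcal R_k\ll\mathcal H^k$.
\item[ii)] At $\mm$-a.e. $x\in\mathcal R_k$ the tangent cone is unique, and it is $(T_xX,\|\cdot\|_x)$ with a multiple of the Lebesgue measure.
\end{enumerate}
The set $\mathcal O_{k,N}$ contains $\ell^p_k$ for every $1<p<\infty$, and its intersection with the Finsler norms is dense in the $C^\infty$ topology. For $k=2$ it contains all Finsler norms.
\end{theorem}

Thus a counterexample to rectifiability must have its tangent norms in a fixed closed and nowhere dense set. We do not know whether this exceptional set is empty, so the problem in full generality remains open.

The hypothesis concerns each point separately. No uniformity in $x$ is required, and nothing is assumed about $X\setminus\mathcal R_k$, the densities of $\mm$, or the branching of geodesics. Being open, $\mathcal O_{k,N}$ contains norms which are neither smooth nor strictly convex, including polyhedral ones. When the tangent norm is Euclidean almost everywhere we recover the theorem of Mondino and Naber \cite{MN}, by a different proof.

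The second result is the law of cosines, with an error that is uniform in the ratio $s/t$.

\begin{theorem}[Cosine formula]\label{thm:cosine}
Let $\ms$ be a $\CD(K,N)$ space and fix $p,q\in X$. For $\mm$-a.e. $x\in\bigcup_k\mathcal R_k$ at which $\|\cdot\|_x$ is strictly convex and differentiable away from the origin, any unit speed geodesics $\gamma,\eta$ from $x$ to $p,q$ have initial velocities in $T_xX$, and
\begin{equation}\label{eq:cosine}
\d(\gamma_s,\eta_t)=\|s\dot\gamma_0-t\dot\eta_0\|_x+o(\min\{s,t\})\qquad\text{as }s,t\downarrow0 .
\end{equation}
In particular, at $\mm$-a.e. point $x$ with Euclidean tangent norm, the angle of \cite{M,HM} satisfies
\begin{equation}\label{eq:angle}
\cos\angle pxq=\lim_{s,t\downarrow0}\frac{s^2+t^2-\d^2(\gamma_s,\eta_t)}{2st}.
\end{equation}
\end{theorem}

For $\RCD^*(K,N)$ spaces, \eqref{eq:angle} was obtained in \cite{HM} for $s/t$ bounded above and below, and the unrestricted limit was posed there as a question.

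The proof of Theorem \ref{thm:main} is a blow-up argument in two parts. The first shows that a blow-up has no more differentials than the original space (Proposition \ref{prop:chart}). Such a statement fails without curvature bounds \cite{LPR}, because differentials can oscillate at smaller and smaller scales; for $\RCD$ spaces it is close to the semicontinuity of dimension in \cite{K}. We attach to every quadratic form $A$ the oscillation of least $A$-energy. It depends analytically on $A$, as in the theory of composite materials \cite{GP}. The curvature bound forces one of its components to vanish whenever $A$ osculates the norm. For a generic norm, analytic continuation then makes the whole oscillation vanish.

The second part shows that the blow-up is a normed space (Theorem \ref{thm:rigid}). Here we construct isometric translations, as in the splitting theorems of Gigli \cite{G-S} and Ohta \cite{O}, but without a Bochner inequality. We solve a transport problem with penalized marginals, of the kind studied in \cite{LMS}, and test its optimality conditions against the convexity of the entropy at both endpoints. This device is related to the flow interchange of \cite{MMS} and to the gradient estimates of \cite{DMSV}.

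\section{Preliminaries}

\subsection{Metric measure spaces}

Throughout, $(X,\d)$ is a complete and separable metric space with more than one point, $\mm$ is a Borel measure with full support which is finite on bounded sets, and $N\in(1,\infty)$. We write $\lip f$ for the local Lipschitz constant and $|\D f|$ for the minimal weak upper gradient \cite{AGS}, and we set $\Ent(\rho\mm):=\int\rho\log\rho\,\d\mm$. We use the following properties of $\CD(K,N)$ spaces.

\begin{itemize}
\item They are proper and geodesic and satisfy the Bishop--Gromov inequality. In particular they are locally doubling and spheres are negligible \cite{S}. They support a local Poincar\'e inequality \cite{R-P}.
\item A function in $W^{1,2}_{loc}$ with $|\D f|\le L$ has an $L$-Lipschitz representative. This follows from \cite{R-I}; see \cite{G-S}.
\item If $K=0$, any two compactly supported probability measures with bounded densities are joined by a $W_2$-geodesic with $\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1)$.
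\item For fixed $K,N$ and normalized measures, the class is compact for pointed measured Gromov--Hausdorff (p-mGH) convergence. A limit of $\CD(K_i,N)$ spaces with $K_i\to0$ is $\CD(0,N)$ \cite{V}.
\end{itemize}

\subsection{Charts and tangent norms}

A \emph{chart} is a pair $(U,\phi)$, with $U\subset X$ Borel and $\phi:X\to\R^k$ Lipschitz, such that every Lipschitz function $f$ has, at a.e. $x\in U$, a unique differential $\d f(x)\in(\R^k)^*$ satisfying
\[
f(y)-f(x)=\d f(x)\big(\phi(y)-\phi(x)\big)+o(\d(x,y)).
\]
For a.e. $x\in U$ the formula $\|\xi\|_{x,*}:=\lip(\xi\circ\phi)(x)$ defines a norm on $(\R^k)^*$. The space $T_xX$ is $\R^k$ with the dual norm $\|\cdot\|_x$. Up to isometry and negligible sets it does not depend on the chart.

\begin{theorem}[\cite{C}, \cite{DMR}]\label{thm:cheeger}
A $\CD(K,N)$ space is covered by countably many charts, up to a negligible set. In each of them $|\D f|=\lip f=\|\d f\|_{x,*}$ a.e. for every Lipschitz $f$, and $\phi_\sharp(\mm\llcorner U)\ll\mathcal L^k$.
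\end{theorem}

\subsection{Blow-ups}

A \emph{blow-up} of a chart at $x$ is a limit $(Y,\hat\phi)$, along some sequence $r\downarrow0$, of the pointed spaces $(X,r^{-1}\d,\mm(B_r(x))^{-1}\mm,x)$ and the maps $r^{-1}(\phi-\phi(x))$. The space $Y$ is a \emph{tangent cone} at $x$.

\begin{definition}
Let $V$ be a finite-dimensional normed space and let $\phi:Y\to V$ be $1$-Lipschitz. For $v\in V$ set
\[
\Gamma_v:=\{(x,y)\in Y\times Y:\ \phi(y)-\phi(x)=v,\ \d(x,y)=\|v\|\}.
\]
We say that $\phi$ \emph{lifts translations} if every $\Gamma_v$ carries a measure $\pi_v$ whose two marginals are the reference measure of $Y$.
\end{definition}

This property is stable under convergence of the spaces, the maps and the norms. Since our spaces are proper and the measures have full support, it implies that for \emph{every} $x$ and $v$ there is $y$ with $(x,y)\in\Gamma_v$. In particular $\lip(\xi\circ\phi)\equiv\|\xi\|_*$, and $\phi$ is an isometry onto $V$ as soon as it is injective.

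\begin{theorem}[\cite{CKS}]\label{thm:CKS}
Let $(U,\phi)$ be a chart of a $\CD(K,N)$ space. For a.e. $x\in U$, every blow-up $\hat\phi:Y\to(T_xX,\|\cdot\|_x)$ is $1$-Lipschitz and lifts translations.
\end{theorem}

Indeed, the theorem on blow-ups in \cite[Section 1]{CKS} states that $\hat\phi$ is a metric submersion and that, for each unit vector $v$, the measure of $Y$ is a superposition of arclength measures on lines along which $\hat\phi$ has velocity $v$. Moving along these lines for time $t$ gives $\pi_{tv}$. As a consequence, for $f$ Lipschitz and a.e. $x$,
\begin{equation}\label{eq:slope}
\min_{\bar B_r(x)}f=f(x)-\big(|\D f|(x)+o(1)\big)r\qquad\text{as }r\downarrow0.
\end{equation}

\subsection{Convergence of functions}

Let $\CD(K,N)$ spaces $(X_i,\d_i,\mm_i,x_i)$ converge to $(Y,\d,\mm,o)$, all being embedded in a proper space $Z$. We say that $(f_i)$ \emph{approximates} a Lipschitz function $f:Y\to\R$ on a set $B\subset Z$ if the $f_i:X_i\to\R$ are equi-Lipschitz and $f_i(z_i)\to f(z)$ whenever $z_i\to z\in B\cap Y$. Uniformly bounded functions $\theta_i$, supported in a fixed ball, \emph{converge strongly} to $\theta$ if for every $\eps>0$ there is $\psi\in C_c(Z)$ with
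\[
\|\theta-\psi\|_{L^2(\mm)}+\limsup_i\|\theta_i-\psi\|_{L^2(\mm_i)}<\eps .
\]
We use the lower semicontinuity of the Cheeger energy under $L^2$-weak convergence, proved for $\CD(K,\infty)$ spaces in \cite[Theorem 6.8]{GMS}:
\begin{equation}\label{eq:GMS}
\int|\D f|^2\,\d\mm\le\liminf_i\int|\D f_i|^2\,\d\mm_i .
\end{equation}

\begin{lemma}\label{lem:mosco}
Let $f:Y\to\R$ be Lipschitz.
\begin{enumerate}
\item[i)] If $f$ has compact support, it is approximated on $Z$ by functions $f_i$ supported in a fixed ball, with $|\D f_i|\le\theta_i$ and $\theta_i\to|\D f|$ strongly.
\item[ii)] If $(f_i')$ approximates $f$ on an open ball $B$ and $0\le\eta\in C_c(B)$, then
\[
\int\eta|\D f|^2\,\d\mm\le\liminf_i\int\eta|\D f_i'|^2\,\d\mm_i .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
i) For $t\in(0,1)$ and $z\in Z$ let
\[
f^t(z):=\min_{y\in Y}\Big\{f(y)+\frac{\d^2(z,y)}{2t}\Big\},
\]
and let $t\,\theta^t(z)$ be the largest distance from $z$ to a minimizer. Then $\theta^t$ is upper semicontinuous on $Z$ and $\lip f^t\le\theta^t$, as in \cite[Section 3]{AGS}. On $Y$ we have $\theta^t\le2\Lip f$ and $f^t\to f$ uniformly as $t\downarrow 0$. By \eqref{eq:slope}, $\theta^t\to|\D f|$ $\mm$-a.e.

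Fix a compactly supported Lipschitz cut-off $\chi$ on $Z$ which equals $1$ near $\supp f$. Then $\lip(\chi f^t)$ has an upper semicontinuous majorant, supported in $\supp\chi$, whose restriction to $Y$ is bounded independently of $t$ and tends to $|\D f|$ in $L^2(\mm)$. We can enlarge it to a continuous majorant with the last two properties, supported in a fixed ball. It suffices to take $f_i:=\chi f^{t_i}|_{X_i}$ with $t_i\downarrow0$ slowly enough. These functions are equi-Lipschitz because the $X_i$ are geodesic.

ii) We may assume that $f$ has compact support and that $\eta\le1$ is Lipschitz. Let $f_i$ be given by i) and put $h_i:=(1-\eta)f_i+\eta f_i'$. Since $f_i-f_i'\to0$ uniformly on $\supp\eta$,
\[
\int|\D h_i|^2\,\d\mm_i\le\int\big((1-\eta)\theta_i^2+\eta|\D f'_i|^2\big)\,\d\mm_i+o(1).
\]
Now apply \eqref{eq:GMS} to $h_i$.
\end{proof}

\section{Admissible norms}

Let $V=(\R^k,\|\cdot\|)$ and define $H(\xi):=\frac12\|\xi\|_*^2$ for $\xi\in V^*$. The subdifferential of $H$ is
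\[
\partial H(\xi)=\{v\in V:\ \|v\|=\|\xi\|_*,\ \xi(v)=\|\xi\|_*^2\}.
\]
Let $\mathcal P$ be the open cone of positive definite symmetric bilinear forms on $V^*$.

\begin{definition}
A pair $(v,A)\in V\times\mathcal P$ is \emph{elliptic} if for some $\xi\ne0$
\begin{equation}\label{eq:beta}
\beta(\zeta):=H(\xi+\zeta)-H(\xi)-\zeta(v)=\tfrac12A(\zeta,\zeta)+o(\|\zeta\|_*^2)\qquad\text{as }\zeta\to0 .
\end{equation}
In this case $v$ is called an \emph{elliptic vector}. Every pair $(v,\lambda A+\mu\,v\otimes v)\in V\times\mathcal P$ with $\lambda>0$ and $\mu\in\R$ is then called \emph{osculating}.
\end{definition}

Nonzero multiples of elliptic vectors are elliptic. The function $\beta$ is convex and grows quadratically at infinity, so \eqref{eq:beta} gives a constant $C$ with
\begin{equation}\label{eq:quadratic}
C^{-1}\|\zeta\|_*^2\le\beta(\zeta)\le C\|\zeta\|_*^2\qquad\text{for all }\zeta\in V^*.
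\end{equation}

\begin{definition}\label{def:adm}
The space $V$ is \emph{admissible} if there is $A_0\in\mathcal P$ with the following property: every real analytic map $\omega:\mathcal P\to V^*$ which satisfies $\omega(A)(v)=0$ for all osculating pairs $(v,A)$ vanishes at $A_0$.
\end{definition}

Taking $\omega$ constant, we see that the elliptic vectors of an admissible space span it.

\begin{lemma}\label{lem:examples}
The spaces $\ell^p_k$, $1<p<\infty$, and all two-dimensional Finsler norms are admissible.
\end{lemma}

\begin{proof}
It suffices to find $A_0$ such that $(v,A_0)$ is osculating for a spanning set of vectors $v$. In $\ell^p_k$, at a point $\xi\in\{\pm1\}^k$, the vector $v=DH(\xi)$ is a multiple of $\xi$. The Hessian there is positive definite and of the form $\lambda\,{\rm Id}+\mu\,v\otimes v$ with $\lambda>0$. So $A_0={\rm Id}$ works.

For a Finsler norm choose an Auerbach basis, that is, unit vectors $v_1,\dots,v_k$ whose dual basis $\xi_1,\dots,\xi_k$ consists of unit covectors. Put $A_0:=\sum_a v_a\otimes v_a$. By homogeneity,
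\begin{equation}\label{eq:auerbach}
DH(\xi_a)=v_a,\qquad D^2H(\xi_a)(\xi_a,\cdot)=v_a=A_0(\xi_a,\cdot).
\end{equation}
If $k=2$ this gives $D^2H(\xi_1)=v_1\otimes v_1+\kappa\,v_2\otimes v_2$ with $\kappa>0$. Hence $(v_1,A_0)$ is osculating, and similarly so is $(v_2,A_0)$.
\end{proof}

\begin{proposition}\label{prop:dense}
Admissible Finsler norms are $C^\infty$-dense among Finsler norms. In particular admissible spaces are dense in $\mathcal B_k$.
\end{proposition}

\begin{proof}
Finsler norms are dense in $\mathcal B_k$, and duality is continuous on them in the $C^\infty$ topology. So it suffices to perturb $H$. We may assume that $k\ge2$ and that $H$ is real analytic away from the origin. Choose $v_a,\xi_a,A_0$ as in \eqref{eq:auerbach}.

For each $a$ pick $b\ne a$ and define
\begin{gather*}
\xi_a(t):=\xi_a+t\xi_b,\qquad v_a(t):=DH(\xi_a(t)),\qquad A_a(t):=D^2H(\xi_a(t)),\\
E_a(t)(\zeta,\zeta):=(A_0-A_a(0))\big(\zeta-\zeta(v_a)\xi_a(t),\ \zeta-\zeta(v_a)\xi_a(t)\big).
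\end{gather*}
Then $E_a(t)(\xi_a(t),\cdot)=0$, and $E_a(0)=A_0-A_a(0)$ by \eqref{eq:auerbach}.

Let $t_j:=2^{-j}$ and $s_j:=e^{-1/t_j}$. For large $j$ choose even, $0$-homogeneous cut-offs $\chi_{a,j}$ which equal $1$ near $\xi_a(t_j)$, have pairwise disjoint supports on the unit sphere, and have $n$-th derivatives $O(t_j^{-n})$ there. Put
\[
\tilde H(\zeta):=H(\zeta)+\frac12\sum_a\sum_{j\ge j_0}s_j\,\chi_{a,j}(\zeta)\,E_a(t_j)(\zeta,\zeta).
\]
As $j_0\to\infty$ we have $\tilde H\to H$ smoothly on the unit sphere, so $\tilde H$ comes from a Finsler norm. For this norm, the pairs $\big(v_a(t_j),A_a(t_j)+s_jE_a(t_j)\big)$ with $j\ge j_0$ are elliptic.

Let $\omega$ be as in Definition \ref{def:adm} for $\tilde H$. The function
\[
F(t,s):=\omega\big(A_a(t)+sE_a(t)\big)\big(v_a(t)\big)
\]
is analytic near $\{0\}\times[0,1]$ and vanishes at the points $(t_j,s_j)$. If it were not identically zero near the origin, we could write $F=s^m(F_m(t)+O(s))$ with $F_m\not\equiv0$. This is impossible, since $|F_m(t_j)|\ge c\,t_j^n\gg s_j$ for some $n$. Therefore $\omega(A_0)(v_a)=F(0,1)=0$ for every $a$, that is, $\omega(A_0)=0$.
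\end{proof}

\section{Charts pass to the limit}

We now consider spaces whose tangent norms are almost constant on a set of almost full measure.

\begin{proposition}\label{prop:chart}
Let $V=(\R^k,\|\cdot\|)$ be admissible and let $\CD(K,N)$ spaces $(X_i,\d_i,\mm_i,x_i)$ converge to $(Y,\d,\mm,o)$. Let $(G_i,\phi_i)$ be charts of $X_i$ such that:
\begin{itemize}
\item the components of $\phi_i$ approximate those of a map $\phi:Y\to V$ which lifts translations;
\item $\mm_i(B_R(x_i)\setminus G_i)\to0$ for every $R>0$;
\item for some $\delta_i\to0$,
\begin{equation}\label{eq:close}
(1+\delta_i)^{-1}\|\cdot\|\le\|\cdot\|_x\le(1+\delta_i)\|\cdot\|\qquad\text{for all }x\in G_i .
\end{equation}
\end{itemize}
Then $(Y,\phi)$ is a chart, and its tangent norm is $\|\cdot\|$ at every point.
\end{proposition}

\begin{proof}
\textbf{Step 1}. We construct a space which records oscillations. Fix an open ball $B\subset Z$ centered at $o$ and a non-principal ultrafilter $\mathcal U$. The bounded sequences $(h_i)$ with $h_i\in L^\infty(B,\mm_i)$ form a commutative $C^*$-algebra, on which $\lim_{\mathcal U}\int_B h_i\,\d\mm_i$ is a positive functional. By the theorems of Gelfand and Riesz, these sequences are represented by functions $[h_i]$ on a finite measure space $(\Omega,\hat\mm)$, in such a way that
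\[
\int[h_i]\,\d\hat\mm=\lim_{\mathcal U}\int_Bh_i\,\d\mm_i
\]
and $[\,\cdot\,]$ commutes with continuous functions of finitely many variables. Restricting functions of $C_c(Z)$ to the $X_i$ identifies $L^2(B,\mm)$ with the subspace of $L^2(\hat\mm)$ associated with a sub-$\sigma$-algebra. Let $\E$ be the corresponding conditional expectation. If $\theta_i\to\theta$ strongly, then $[\theta_i]=\theta$.

If $(f_i)$ approximates a Lipschitz function $f$ on $B$, we write $[\d f_i]\in L^\infty(\hat\mm;V^*)$ for the class of $1_{G_i}\d f_i$. Our assumptions give $\|[\d f_i]\|_*=[|\D f_i|]$ a.e. Let $\mathcal C$ be the closure in $L^2(\hat\mm;V^*)$ of the linear space of the $[\d h_i]$, where $(h_i)$ approximates $0$ on $B$. The closed affine space
\[
\mathcal D_f:=[\d f_i]+\mathcal C
\]
depends only on $f$, and does so linearly. Lemma \ref{lem:mosco} ii) gives
\begin{equation}\label{eq:lower}
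\E\,H(\zeta)\ge\tfrac12|\D f|^2\qquad\text{for all }\zeta\in\mathcal D_f .
\end{equation}
Lemma \ref{lem:mosco} i), applied to a cut-off of $f$, gives $\zeta_f\in\mathcal D_f$ with $H(\zeta_f)\le\frac12|\D f|^2$. By \eqref{eq:lower},
\begin{equation}\label{eq:optimal}
H(\zeta_f)=\tfrac12|\D f|^2\qquad\hat\mm\text{-a.e.}
\end{equation}

Each constant $\xi\in V^*$ belongs to $\mathcal D_{\xi\circ\phi}$, and $|\D(\xi\circ\phi)|=\|\xi\|_*$. Hence $\E H(\xi+t\zeta)\ge H(\xi)$ for all $\zeta\in\mathcal C$ and $t\in\R$. Differentiating at $t=0$, we get $\E\zeta(v)=0$ for every elliptic vector $v$. These vectors span $V$, so $\E\zeta=0$ for all $\zeta\in\mathcal C$. We can therefore define
\[
\partial f:=\E\zeta\qquad\text{for any }\zeta\in\mathcal D_f .
\]

\textbf{Step 2}. Fix $f$. For $A\in\mathcal P$ let $\omega(A)$ be the minimizer of $\int A(\zeta,\zeta)\,\d\hat\mm$ on $\mathcal D_f$. If $P$ is the orthogonal projection onto $\mathcal C$ for an auxiliary scalar product on $V^*$, then
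\[
\omega(A)=\zeta_f-(PA|_{\mathcal C})^{-1}PA\zeta_f ,
\]
so $\omega:\mathcal P\to L^2(\hat\mm;V^*)$ is real analytic. We claim that
\begin{equation}\label{eq:claim}
\omega(A)(v)=\partial f(v)\qquad\text{for every osculating pair }(v,A).
\end{equation}

Suppose first that $(v,A)$ is elliptic, with $\xi$ and $\beta$ as in \eqref{eq:beta}. For $\eps>0$ put
\[
u_\eps:=\xi\circ\phi+\eps f,\qquad\zeta^\eps:=\eps^{-1}(\zeta_{u_\eps}-\xi)\in\mathcal D_f .
\]
By \eqref{eq:lower} and \eqref{eq:optimal}, $\zeta^\eps$ minimizes $\int H(\xi+\eps\zeta)\,\d\hat\mm$ on $\mathcal D_f$. Since $\int\zeta(v)\,\d\hat\mm$ is constant on $\mathcal D_f$, it also minimizes $\int\beta(\eps\zeta)\,\d\hat\mm$. Thus, by \eqref{eq:beta}, \eqref{eq:quadratic} and dominated convergence,
\begin{equation}\label{eq:energy}
\eps^{-2}\int\beta(\eps\zeta^\eps)\,\d\hat\mm\le\eps^{-2}\int\beta(\eps\,\omega(A))\,\d\hat\mm\ \longrightarrow\ \frac12\int A(\omega(A),\omega(A))\,\d\hat\mm .
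\end{equation}
By \eqref{eq:quadratic} the $\zeta^\eps$ are bounded in $L^2$. Let $\zeta\in\mathcal D_f$ be a weak limit along a sequence $\eps\downarrow0$.

The convex functions $\eps^{-2}\beta(\eps\,\cdot)$ converge to $\frac12A(\cdot,\cdot)$. Their subgradients at any $\zeta'\in V^*$ therefore converge to $A(\zeta',\cdot)$, and they are bounded by $C\|\zeta'\|_*$. Using the subgradient inequality at $\zeta$, we see that the lower limit of the left-hand side of \eqref{eq:energy} is at least $\frac12\int A(\zeta,\zeta)\,\d\hat\mm$. Hence $\zeta=\omega(A)$.

On the other hand, \eqref{eq:optimal} reads
\[
\zeta^\eps(v)=\eps^{-1}\big(\tfrac12|\D u_\eps|^2-H(\xi)\big)-\eps^{-1}\beta(\eps\zeta^\eps).
\]
The first term on the right is a function on $Y$, and the second is $O(\eps)$ in $L^1$ by \eqref{eq:energy}. It follows that $\zeta^\eps(v)-\E\zeta^\eps(v)\to0$ in $L^1$. Since $\E\zeta^\eps=\partial f$, this proves \eqref{eq:claim} for elliptic pairs.

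Now let $A'=\lambda A+\mu\,v\otimes v\in\mathcal P$. For $\zeta\in\mathcal C$,
\[
\int A'(\omega(A),\zeta)\,\d\hat\mm=\mu\int\partial f(v)\,\E\zeta(v)\,\d\mm=0 .
\]
So $\omega(A')=\omega(A)$, and \eqref{eq:claim} holds for $(v,A')$ as well.

\textbf{Step 3}. For every $h\in L^2(\hat\mm)$, Definition \ref{def:adm} applies to the analytic map $A\mapsto\int(\omega(A)-\partial f)h\,\d\hat\mm$. Hence $\partial f=\omega(A_0)\in\mathcal D_f$. By \eqref{eq:lower}, Jensen's inequality and \eqref{eq:optimal},
\[
\tfrac12|\D f|^2\le H(\partial f)=H(\E\zeta_f)\le\E H(\zeta_f)=\tfrac12|\D f|^2 .
\]
Apply this to $f-\xi\circ\phi$ for all rational $\xi$. At a.e. $x\in B\cap Y$ we obtain
\[
\lip(f-\xi\circ\phi)(x)=\|\partial f(x)-\xi\|_*
\]
for these $\xi$, and then for all $\xi\in V^*$ by continuity. Thus $\partial f(x)$ is the unique differential of $f$ at $x$ with respect to $\phi$. The ball $B$ was arbitrary and $\lip(\xi\circ\phi)\equiv\|\xi\|_*$, so the proof is complete.
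\end{proof}

\section{Rigidity of the limit}

The goal of this section is the following theorem, whose hypotheses are in force throughout the section.

\begin{theorem}\label{thm:rigid}
Let $V$ be a finite-dimensional normed space spanned by its elliptic vectors, and let $(Y,\d,\mm)$ be a $\CD(0,N)$ space. If $\phi:Y\to V$ lifts translations and $(Y,\phi)$ is a chart, then $\phi$ is an isometry.
\end{theorem}

For $f$ Lipschitz with compact support and $v\in V$, dominated convergence gives
\begin{equation}\label{eq:div}
\int\d f(v)\,\d\mm=\lim_{t\downarrow0}\frac1t\int\big(f(y)-f(x)\big)\,\d\pi_{tv}(x,y)=0 .
\end{equation}

The first lemma estimates the derivative of the entropy at an endpoint. It follows the idea of the proof of the Laplacian comparison in \cite{G-O}.

\begin{lemma}\label{lem:entropy}
Let $\mu_0=\rho_0\mm$ and $\mu_1=\rho_1\mm$ have the same mass, bounded densities, and compact supports inside an open ball $B$. Assume that $\rho_0$ is Lipschitz. Let $u_0,u_1$ be Lipschitz functions with
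\[
u_0(x)+u_1(y)+\tfrac12\d^2(x,y)\ge0\qquad\text{on }B\times B,
\]
with equality on the support of some coupling of $\mu_0$ and $\mu_1$. Then
\[
\Ent(\mu_1)-\Ent(\mu_0)\ge\int\min_{w\in\partial H(\d u_0)}\d\rho_0(w)\,\d\mm .
\]
\end{lemma}

\begin{proof}
We may assume that the mass is $1$. Let $\Pi$ be an optimal plan on geodesics along which the entropy inequality holds, and let $\mu_t$ be its marginals. By duality, equality holds in the hypothesis at $(\gamma_0,\gamma_1)$ for $\Pi$-a.e. $\gamma$. So $u_0+\frac12\d^2(\cdot,\gamma_1)$ has a local minimum at $\gamma_0$. Moreover $u_0$ and $\rho_0$ are differentiable at $\gamma_0$ for $\Pi$-a.e. $\gamma$.

Fix such a $\gamma$, of length $\ell$. Testing the minimality on pairs $(\gamma_0,y)\in\Gamma_v$ with $v$ small gives $\|\d u_0(\gamma_0)\|_*\le\ell$. Any limit point $w$ of $t^{-1}(\phi(\gamma_t)-\phi(\gamma_0))$ as $t\downarrow 0$ has $\|w\|\le\ell$. Testing the minimality along $\gamma$ gives $\d u_0(\gamma_0)(w)\ge\ell^2$. Hence $w\in\partial H(\d u_0(\gamma_0))$.

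Let $B'$ be a ball containing all these geodesics. For $\theta>0$ put $F_t:=\log(\rho_0+\theta t)$. Jensen's inequality gives
\begin{align*}
\Ent(\mu_t)&\ge\int F_t\,\d\mu_t-\log\int_{B'}e^{F_t}\,\d\mm\\
&\ge\Ent(\mu_0)+\int\big(F_t(\gamma_t)-F_t(\gamma_0)\big)\,\d\Pi-\theta t\,\mm(B').
\end{align*}
Since $|\rho_0(\gamma_t)-\rho_0(\gamma_0)|\le Ct$, we have $|F_t(\gamma_t)-F_t(\gamma_0)|\le C_\theta\,t/\rho_0(\gamma_0)$, and $1/\rho_0(\gamma_0)$ is $\Pi$-integrable. Divide by $t$, use the convexity inequality and Fatou's lemma as $t\downarrow0$, and finally let $\theta\downarrow0$. As $\d\rho_0=0$ a.e. on $\{\rho_0=0\}$, the claim follows.
\end{proof}

Fix an elliptic vector $v$, with $\xi$ and $\beta$ as in \eqref{eq:beta}, and define
\[
b:=\xi\circ\phi,\qquad c(x,y):=\tfrac12\d^2(x,y)+b(x)-b(y)+H(\xi).
\]
Then $c\ge\frac12(\d-\|v\|)^2$. Since $\partial H(\xi)=\{v\}$, the zero set of $c$ is $\Gamma_v$.

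\begin{lemma}\label{lem:unique}
There is an a.e. invertible, measure preserving map $T_v:Y\to Y$ with graph in $\Gamma_v$. If $\pi$ is a compactly supported measure on $\Gamma_v$ whose marginals $\mu_0,\mu_1$ have bounded densities, then $\mu_1=(T_v)_\sharp\mu_0$. In particular $T_v$ is the only measure preserving map with graph in $\Gamma_v$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:entropy} with $u_0=b$ and $u_1=H(\xi)-b$. By \eqref{eq:div}, the marginals of any $\pi$ as in the statement satisfy
\begin{equation}\label{eq:monotone}
\Ent(\mu_1)\ge\Ent(\mu_0)\qquad\text{if the density of $\mu_0$ is Lipschitz.}
\end{equation}
Take $\pi=\rho(x)\pi_v$, with $\rho\ge0$ Lipschitz and compactly supported. The density of its second marginal is the conditional expectation of $\rho(x)$ given $y$. By \eqref{eq:monotone} equality holds in Jensen's inequality, so $\rho(x)$ is $\pi_v$-a.e. a function of $y$. Using countably many $\rho$, we see that $x$ is $\pi_v$-a.e. a function of $y$. The same argument applies to the transpose of $\pi_v$, which lives on $\Gamma_{-v}$. This gives the map $T=T_v$.

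Now let $\pi$ have marginals $\sigma_0\mm$ and $\sigma_1\mm$. Let $\rho\ge0$ be Lipschitz, compactly supported, and positive on a closed ball outside which $\sigma_0$ and $\sigma_1\circ T$ vanish. For small $s>0$ apply \eqref{eq:monotone} to
\[
s\pi+({\rm id},T)_\sharp\big((\rho-s\sigma_0)\mm\big).
\]
Its first marginal is $\rho\mm$, and its second is the image under $T$ of $(\rho+s(\sigma_1\circ T-\sigma_0))\mm$. Differentiating at $s=0$ gives $\int(\sigma_1\circ T-\sigma_0)\log\rho\,\d\mm\ge0$. On that ball $\log\rho$ is an arbitrary Lipschitz function, so $\sigma_1\circ T=\sigma_0$.

The last assertion follows by taking $\pi=({\rm id},T')_\sharp(\sigma\mm)$, for a competitor $T'$ and arbitrary bounded, compactly supported $\sigma\ge0$.
\end{proof}

The next proposition is the key estimate of this section.

\begin{proposition}\label{prop:isometry}
The map $T_v$ coincides a.e. with an isometry of $Y$.
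\end{proposition}

\begin{proof}
Write $T=T_v$. Fix $x_0\in Y$, $r>0$, and a $1$-Lipschitz function $g_1$ with $|g_1|\le r$. We first show that $g_1\circ T\in W^{1,2}(B_r(x_0))$ and
\begin{equation}\label{eq:ball}
\int_{B_r(x_0)}|\D(g_1\circ T)|^2\,\d\mm\le C\,\mm(B_r(x_0)),
\end{equation}
where $C$ depends only on $N$ and on the constant in \eqref{eq:quadratic}.

\textbf{Step 1}. Put $g_0:=3r-\d(x_0,\cdot)$ and $Q:=\bar B_{4r+\|v\|+2}(x_0)$. For $\eps>0$ minimize
\[
\mathcal F_\eps(\pi):=\frac1\eps\int c\,\d\pi+\sum_{j=0,1}\int\Big(\tfrac23\rho_j^{3/2}-g_j\rho_j\Big)\,\d\mm
\]
among finite non-negative measures $\pi$ on $Q\times Q$ with marginals $\rho_0\mm$ and $\rho_1\mm$. A minimizer $\pi$ exists by the direct method. Put $w_j:=\rho_j^{1/2}$. Adding to $\pi$ small product measures with bounded densities, and multiplying $\pi$ by constants, we find that
\begin{equation}\label{eq:EL}
w_0(x)-g_0(x)+w_1(y)-g_1(y)+\eps^{-1}c(x,y)\ge0
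\end{equation}
for $\mm\otimes\mm$-a.e. $(x,y)\in Q\times Q$, and that the left-hand side has zero integral against $\pi$.

Consider the Lipschitz function
\[
\tilde w_0(x):=\Big(g_0(x)+\esssup_{y\in Q}\big\{g_1(y)-w_1(y)-\eps^{-1}c(x,y)\big\}\Big)^+ .
\]
We have $w_0\ge\tilde w_0$ a.e. Moreover, for a.e. $y$, inequality \eqref{eq:EL} holds for all $x\in Q$ with $\tilde w_0$ in place of $w_0$. Integrating against $\pi$ gives $\int(\tilde w_0-w_0)\rho_0\,\d\mm\ge0$, so $w_0=\tilde w_0$ a.e. The symmetric formula holds for $w_1$. Thus $w_0,w_1$ are Lipschitz, and \eqref{eq:EL} holds on all of $Q\times Q$, with equality on $\supp\pi$.

These formulas also show that $w_j\le4r$ and that $w_0=0$ outside $B_{4r}(x_0)$. For small $\eps$, the bound $c\ge\frac12(\d-\|v\|)^2$ shows that $w_1=0$ outside $B_{4r+\|v\|+1}(x_0)$. We extend both functions by zero.

\textbf{Step 2}. By \eqref{eq:EL}, Lemma \ref{lem:entropy} applies in both directions to the potentials
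\[
u_0:=b+\eps(w_0-g_0),\qquad u_1:=H(\xi)-b+\eps(w_1-g_1).
\]
If $w\in\partial H(\d u_0)$, then $w-v$ is a subgradient of $\beta$ at $\eps(\d w_0-\d g_0)$. Therefore
\[
\eps\,\d w_0(w-v)\ge\beta\big(\eps(\d w_0-\d g_0)\big)-\beta(-\eps\,\d g_0).
\]
Since $\d\rho_0=2w_0\,\d w_0$ and $\int\d\rho_0(v)\,\d\mm=0$, we deduce from \eqref{eq:quadratic} that
\[
\Ent(\rho_1\mm)-\Ent(\rho_0\mm)\ge2\eps\int w_0\big(C^{-1}\|\d w_0-\d g_0\|_*^2-C\big)\,\d\mm .
\]
The same inequality holds with the indices $0$ and $1$ exchanged, by using $-\xi,-v$ in place of $\xi,v$. When we add the two, the entropies cancel and we obtain
\begin{equation}\label{eq:gradient}
\int w_0\,|\D w_0|^2\,\d\mm\le C\int(w_0+w_1)\,\d\mm ,
\end{equation}
with $C$ independent of $\eps$.

\textbf{Step 3}. Let $\eps\downarrow0$. The minimizers have uniformly bounded marginals, and $\int c\,\d\pi=O(\eps)$ because $\mathcal F_\eps(\pi)\le0$. So every weak limit is carried by $\Gamma_v$. By Lemma \ref{lem:unique} its marginals are $\rho\mm$ and $T_\sharp(\rho\mm)$ for some $\rho$. Along the corresponding sequence,
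\[
\liminf\ \min\mathcal F_\eps\ge\int\Big(\tfrac43\rho^{3/2}-(g_0+g_1\circ T)\rho\Big)\,\d\mm .
\]
The right-hand side is uniquely minimized by $\rho=\bar w^2$, where $\bar w:=\frac12(g_0+g_1\circ T)^+$. Its minimum value is $\mathcal F_\eps\big(({\rm id},T)_\sharp(\bar w^2\mm)\big)$, for every $\eps$. It follows that $\rho=\bar w^2$ and that the $L^{3/2}$ norms of $\rho_0$ and $\rho_1$ converge to that of $\bar w^2$. Hence $w_0\to\bar w$ and $w_1\to\bar w\circ T^{-1}$ in $L^3$.

By \eqref{eq:gradient} and lower semicontinuity, $\bar w^{3/2}\in W^{1,2}(Y)$ and
\[
\int|\D(\bar w^{3/2})|^2\,\d\mm\le C\int\bar w\,\d\mm\le Cr\,\mm(B_{4r}(x_0)).
\]
On $B_r(x_0)$ we have $\bar w\ge r/2$ and $g_1\circ T=2\bar w-g_0$. The chain rule and the doubling property give \eqref{eq:ball}.

\textbf{Step 4}. Let $g$ be bounded and $1$-Lipschitz. Taking $r$ large in \eqref{eq:ball} shows that $g\circ T\in W^{1,2}_{loc}$. For arbitrary $r$, apply \eqref{eq:ball} to $r\sin(g/r)$ and $r\cos(g/r)$ and add the results. This gives \eqref{eq:ball} for $g$ on every ball. By Lebesgue's differentiation theorem $|\D(g\circ T)|\le C$ a.e., so $g\circ T$ has a $C$-Lipschitz representative.

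Using countably many truncated distance functions $g$, we conclude that $T$ has a Lipschitz representative. By continuity it satisfies $\phi\circ T=\phi+v$ everywhere. Consequently, if $g$ is differentiable at $T(x)$, then $g\circ T$ is differentiable at $x$ with the same differential. This is the case for a.e. $x$, so in fact $|\D(g\circ T)|\le1$. Hence $T$ is $1$-Lipschitz. The same holds for $T^{-1}=T_{-v}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $v,v'$ be elliptic and $s,t>0$. The maps $T_{v'}T_vT_{v'}^{-1}$ and $T_{sv}T_{tv}$ preserve $\mm$, and their graphs lie in $\Gamma_v$ and $\Gamma_{(s+t)v}$ respectively. By Lemma \ref{lem:unique} they equal $T_v$ and $T_{(s+t)v}$.

A basis $v_1,\dots,v_k$ of elliptic vectors therefore generates an isometric action of $V$ on $Y$,
\[
S_a:=T_{a_1v_1}\cdots T_{a_kv_k},\qquad a=\sum_j a_jv_j,
\]
where $T_0:={\rm id}$. It satisfies $\phi\circ S_a=\phi+a$ and $\d(x,S_ax)\le C\|a\|$. Hence any orbit $O$ is closed, and $\phi$ is injective on it.

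The function $f:={\rm dist}(\cdot,O)$ is Lipschitz and invariant, so $\d f(v_j)=0$ a.e. for every $j$. Thus $|\D f|=0$ and $f\equiv0$. We conclude that $O=Y$, so $\phi$ is injective, and hence an isometry.
\end{proof}

\section{Tangent cones and the cosine formula}

The two previous sections combine into a statement which is stable under small perturbations of the norm.

\begin{proposition}\label{prop:stable}
For every admissible $V=(\R^k,\|\cdot\|)$ and every $N$ there is $\delta>0$ with the following property. Let $(G,\phi)$ be a chart of a $\CD(K,N)$ space such that $(1+\delta)^{-1}\|\cdot\|\le\|\cdot\|_x\le(1+\delta)\|\cdot\|$ on $G$. Then
\begin{equation}\label{eq:colip}
\liminf_{y\to x}\frac{\|\phi(y)-\phi(x)\|}{\d(x,y)}\ge\frac12\qquad\text{for a.e. }x\in G .
\end{equation}
\end{proposition}

\begin{proof}
Suppose not. Then there are $\CD(K_i,N)$ spaces $X_i$, and charts $(G_i,\phi_i)$ of positive measure, such that \eqref{eq:close} holds with $\delta_i=1/i$ and the inequality in \eqref{eq:colip} fails at every point of $G_i$.

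As a map into $V$, $\phi_i$ has local Lipschitz constant at most $2$ on $G_i$. After shrinking $G_i$ we may assume that $\phi_i|_{G_i}$ is $3$-Lipschitz. We replace $\phi_i$ by an extension of $\phi_i|_{G_i}$ whose Lipschitz constant depends only on $V$. Near a density point $x$ of $G_i$ this changes $\phi_i$ by $o(\d(x,\cdot))$, so it affects neither the chart nor \eqref{eq:colip}.

Choose a density point $x_i$ of $G_i$ to which Theorem \ref{thm:CKS} applies. Some blow-up at $x_i$ contains a point at distance $1$ from the base point whose image has norm at most $\frac12$. Along a subsequence these blow-ups converge to a pointed $\CD(0,N)$ space $(Y,o)$ with a map $\phi:Y\to V$. This map lifts translations, and there is $y\in Y$ with
\[
\d(o,y)=1,\qquad\|\phi(y)-\phi(o)\|\le\tfrac12 .
\]
By a diagonal argument, $(Y,\phi)$ is also the limit of rescalings of $(X_i,\phi_i)$ at $x_i$ by radii $r_i$. We can take $r_i$ so small that $|K_i|r_i^2\le1$ and that the complement of $G_i$ has rescaled measure at most $1/i$ in the rescaled ball of radius $i$. Proposition \ref{prop:chart} and Theorem \ref{thm:rigid} now show that $\phi$ is an isometry, a contradiction.
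\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each admissible $V$, take the open Banach--Mazur ball of radius $\log(1+\delta)$ around $V$, with $\delta$ given by Proposition \ref{prop:stable}. Let $\mathcal O_{k,N}$ be the union of these balls. It is open, and by Lemma \ref{lem:examples} and Proposition \ref{prop:dense} it is dense and contains the norms listed in the statement.

Countably many of the balls cover $\mathcal O_{k,N}$. Composing charts with rational linear maps, we can thus cover almost all of $\mathcal R_k$ by countably many charts $(G,\phi)$ to which Proposition \ref{prop:stable} applies. By \eqref{eq:colip}, almost all of $G$ is covered by the sets
\[
G^j:=\big\{x\in G:\ \|\phi(y)-\phi(x)\|\ge\tfrac13\d(x,y)\ \text{ for all }y\in B_{1/j}(x)\big\}.
\]
The map $\phi$ is bi-Lipschitz on subsets of $G^j$ of diameter less than $1/j$. Together with the last assertion of Theorem \ref{thm:cheeger}, this proves i).

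Let $x$ be a density point of $G^j$ to which Theorem \ref{thm:CKS} applies, and let $(Y,\hat\phi)$ be any blow-up at $x$. By the doubling property every point of $Y$ is a limit of points of $G^j$, so $\hat\phi$ is injective. Since it lifts translations, it is an isometry onto $(T_xX,\|\cdot\|_x)$, and the image of the measure is translation invariant. This proves ii).
\end{proof}

The argument shows that every blow-up of the chart is an isometry. Hence, at a.e. $x\in\mathcal R_k$,
\begin{equation}\label{eq:flat}
\sup_{y,z\in B_r(x)}\big|\,\d(y,z)-\|\phi(y)-\phi(z)\|_x\big|=o(r).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:cosine}]
Let $x\notin\{p,q\}$ satisfy \eqref{eq:flat}, and assume that $r_p:=\d(p,\cdot)$ and $r_q:=\d(q,\cdot)$ are differentiable at $x$. Their differentials have norm $1$. Every limit point $u$ of $s^{-1}(\phi(\gamma_s)-\phi(x))$ satisfies $\|u\|_x\le1$ and $\d r_p(u)=-1$. By strict convexity there is only one such vector, which we call $u=\dot\gamma_0$. In the same way we define $w=\dot\eta_0$. Then $\ell:=-\d r_q(x)$ is the differential of the norm at $w$.

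Fix $M>1$. By \eqref{eq:flat}, formula \eqref{eq:cosine} holds in the range $M^{-1}\le s/t\le M$. If $t\ge Ms$, the triangle inequality gives
\begin{align*}
\d(\gamma_s,\eta_t)&\ge r_q(\gamma_s)-r_q(\eta_t)=t-s\,\ell(u)+o(s),\\
\d(\gamma_s,\eta_t)&\le\d(\gamma_s,\eta_{Ms})+t-Ms=t+s\big(\|Mw-u\|_x-M\big)+o(s).
\end{align*}
The quantity $\|su-tw\|_x$ satisfies the same two bounds, without the error terms. Since $\|Mw-u\|_x-M\to-\ell(u)$ as $M\to\infty$, and the case $s\ge Mt$ is symmetric, \eqref{eq:cosine} follows.

If the norm is Euclidean, squaring \eqref{eq:cosine} gives
\[
\d^2(\gamma_s,\eta_t)=s^2+t^2-2st\langle u,w\rangle+o(st).
\]
Finally, by the definition of the angle in \cite{M,HM},
\[
\cos\angle pxq=\lim_{\eps\to0}\frac{\lip(r_p+\eps r_q)^2(x)-\lip(r_p)^2(x)}{2\eps}=\langle\d r_p,\d r_q\rangle(x)=\langle u,w\rangle .
\]
This proves \eqref{eq:angle}.
\end{proof}

\begin{remark}
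It is natural to ask whether $\mathcal O_{k,N}$ can be taken to be all of $\mathcal B_k$, which would settle the rectifiability problem completely. Our argument does not decide this for $\ell^1_k$ and $\ell^\infty_k$, nor for every Finsler norm when $k\ge3$. For Finsler norms the only missing step is Proposition \ref{prop:chart}, since Theorem \ref{thm:rigid} applies to all of them. The constant in Proposition \ref{prop:stable} is obtained by compactness and is not explicit. We also make no claim that only one $\mathcal R_k$ has positive measure; general $\CD(K,N)$ spaces need not have constant dimension \cite{Ma}.
\end{remark}

\end{document}
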